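\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\dg}{\mathfrak d}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\id}{id}

\title{Exotic 2-knots with diffeomorphic exteriors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We construct pairs of smooth 2-spheres in the standard 4-sphere that are topologically isotopic and have diffeomorphic exteriors, but are not related by any diffeomorphism. We also find 2-knots with arbitrarily many Seifert solids that are topologically isotopic rel boundary and smoothly inequivalent. The proofs use a product formula for the real Seiberg--Witten degree under sums along circles, applied in a finite cover, and a spin bordism invariant. The numerical input is the Alexander polynomial of one classical knot at $\sqrt{-1}$.
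\end{abstract}
\maketitle

\section{Introduction}

In 1962, Gluck~\cite{Gluck} proved that at most two 2-knots can have the same exterior. The second is the \emph{Gluck twist} $K^*$ of the first knot $K$. It is obtained by regluing $S^2\times D^2$ using the map that rotates $S^2\times\{e^{i\theta}\}$ through the angle $\theta$. Cappell--Shaneson~\cite{CS} and Gordon~\cite{Gordon} showed that $K$ and $K^*$ can be different, and Plotnick~\cite{Plotnick} gave many more examples. These pairs are separated by homotopy theory, so they already differ as topological knots. This leaves open the purely smooth part of the complement problem. Is a smooth 2-knot determined by the diffeomorphism type of its exterior together with its topological isotopy class?

The usual ways of detecting exotic surfaces in $S^4$ are poorly suited to this question. The double branched covers of $K$ and $K^*$ are diffeomorphic. Miyazawa's real Seiberg--Witten degree~\cite{Miyazawa} of a 2-knot can be computed on the surgered manifold~\cite{MPT}, which $K$ and $K^*$ share. The exotic projective planes of~\cite{Miyazawa} have non-diffeomorphic exteriors. Baraglia~\cite{Baraglia} found smoothly non-isotopic surfaces with diffeomorphic complements in larger 4-manifolds, but we know of no earlier exotic pair of closed surfaces in $S^4$ with diffeomorphic exteriors.

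Call two submanifolds of $S^4$ \emph{equivalent} if a diffeomorphism of $S^4$, not necessarily preserving orientation, takes one to the other. Our main theorem answers the question in the negative.

\begin{thm}\label{thm:main}
There are smooth 2-knots $J_{a,b}$ in the standard $S^4$, indexed by integers $a,b\ge0$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item All of the $J_{a,b}$ are topologically isotopic.
\item The exteriors of $J_{a,b}$ and $J_{a',b'}$ are diffeomorphic if and only if $\{a,b\}=\{a',b'\}$.
\item The knots $J_{a,b}$ and $J_{a',b'}$ are equivalent if and only if $(a,b)=(a',b')$.
\end{enumerate}
\end{thm}

Thus $J_{1,0}$ and $J_{0,1}$ form an exotic pair with a common exterior. The knot $J_{0,0}$ is $K\#K^*$, where $K$ is the 3-twist-spun trefoil. The Gluck twist exchanges its two summands. We change the smooth structure of the exterior $a$ times in the first summand and $b$ times in the second. The real degrees of two six-fold covers recover $a$ and $b$, and a spin bordism class records which number belongs to which summand.

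Taking split unions in which the $k$-th component is $J_{k,0}$ or $J_{0,k}$ gives the following.

\begin{cor}
For every $n$ there are $2^n$ pairwise inequivalent $n$-component links of 2-spheres in $S^4$ that are topologically isotopic and have diffeomorphic exteriors.
\end{cor}

The construction also applies in codimension one. Budney and Gabai~\cite{BG} found non-isotopic 3-balls in $S^4$ with a common boundary, and Auckly and Ruberman~\cite{AR} found exotic embeddings of closed homology spheres in $S^4$.

\begin{thm}\label{thm:solids}
For every $n$ there is a smooth 2-knot in $S^4$ bounding smooth submanifolds $Y_0,\dots,Y_n$, each diffeomorphic to the punctured quaternionic space $S^3/Q_8$, that are pairwise inequivalent. Any two of them are related by a topological ambient isotopy fixing the knot pointwise.
\end{thm}

We now describe the two results on which the proofs rest.

\subsubsection*{Circle sum formula}
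A \emph{twisted spin structure} on a closed oriented 4-manifold $X$ is a pair $(\sigma,\alpha)$, where $\sigma$ is a spin structure and $\alpha\in H^1(X;\Z/4)$. Let $\lambda$ be the flat real line bundle given by $\alpha\bmod 2$. The structure is \emph{admissible} if $H^2(X;\lambda)=0$. It then has a degree
\[\dg(X)=\dg(X,\sigma,\alpha)\in\Z_{\ge0}.\]
This is a version of Miyazawa's degree for the $\mathrm{Pin}^-(2)$-monopole equations of Nakamura~\cite{Nakamura}; see also~\cite{BaragliaReal}.

Given framed oriented loops $\gamma\subset X$ and $t\subset Z$, the \emph{circle sum} $X\#_\gamma Z$ is formed by removing their tubular neighbourhoods and identifying the resulting copies of $S^1\times S^2$ by a fibrewise reflection. A twisted spin structure on $S^1\times S^2$ extends uniquely over $S^1\times B^3$. Hence a structure on $X\#_\gamma Z$ induces structures on $X$ and $Z$.

\begin{thm}\label{thm:sum}
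Fix a twisted spin structure on $X\#_\gamma Z$. Suppose that the induced structures on $X$ and $Z$ are admissible and that $H^1(Z;\lambda)\to H^1(t;\lambda)$ is onto. Then the structure on $X\#_\gamma Z$ is admissible, and
\[\dg(X\#_\gamma Z)=\dg(X)\,\dg(Z).\]
\end{thm}

The closest earlier results are the gluing theorem of~\cite{Miyazawa}, the satellite formulas of Bohm and Montague~\cite{BM}, and the surgery formula of Kuhrman~\cite{Kuhrman}. We need to allow loops on which $\lambda$ is trivial as well as loops on which it is not. We give a direct proof of both cases at once, based on Bauer's method of exchanging necks~\cite{Bauer}.

\subsubsection*{A companion of degree three}
The manifold that we insert into knot exteriors is the following.

\begin{thm}\label{thm:companion}
There are a mapping torus $Z$ of an involution of an integral homology 3-sphere, and a loop $t\subset Z$ generating $H_1(Z)=\Z$, such that:
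\begin{enumerate}[label=(\roman*)]
\item $\dg(Z,\sigma,\alpha)=3$ for both orientations, every $\sigma$, and every $\alpha$ with $\alpha(t)$ odd;
\item the quotient of $\pi_1(Z)$ by the normal closure of $t^4$ is cyclic of order four;
\item surgery on $t$, with either framing, gives the standard $S^4$.
\end{enumerate}
\end{thm}

Circle sum with $Z$ along a loop in a knot exterior is a satellite operation, and its effect on the knot group is as described by Kanenobu~\cite{Kanenobu}. By (ii), the group is unchanged if the loop has order four. This plays the role that the meridian of order two plays in~\cite{Miyazawa}.

\subsection{Organization of the paper}
Section~\ref{sec:degree} defines $\dg$ and computes it in three cases. Section~\ref{sec:sum} proves Theorem~\ref{thm:sum}. Section~\ref{sec:companion} proves Theorem~\ref{thm:companion} and shows that the relevant circle sums are topologically trivial. Section~\ref{sec:knots} deduces Theorems~\ref{thm:main} and~\ref{thm:solids}.

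\section{The twisted degree}\label{sec:degree}

We define the degree after solving the curvature equation for the connection. This leaves a single equation for the spinor.

\subsection{Leray--Schauder degree}
Let $D\colon\mathcal E\to\mathcal E'$ be a Fredholm operator of index zero between real Banach spaces. Let $\mathcal C\colon\mathcal E\to\mathcal E'$ be continuous and take bounded sets to precompact sets. Suppose $\Omega\subset\mathcal E$ is open and the zeros of $D+\mathcal C$ in $\overline\Omega$ form a bounded subset of $\Omega$. Choose a finite-rank operator $P$ with $D+P$ invertible. By the \emph{degree} of $D+\mathcal C$ on $\Omega$ we mean the absolute value of the Leray--Schauder degree of
\[\id+(D+P)^{-1}(\mathcal C-P).\]
It is independent of $P$ and multiplicative under products. It is invariant under homotopies along which the condition on the zeros holds uniformly. If $\Omega$ is not mentioned, it is $\mathcal E$.

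\begin{lem}\label{lem:circle}
Suppose $S^1$ acts continuously by linear isometries on $\mathcal E$ and $\mathcal E'$, the maps $D,\mathcal C,P$ are equivariant, and the zeros of $D+\mathcal C$ are bounded. Then $D+\mathcal C$ has the same degree as its restriction to the fixed subspaces.
\end{lem}

\begin{proof}
The union of the finite-dimensional invariant subspaces of $\mathcal E$ is dense. On a large ball, approximate $(D+P)^{-1}(\mathcal C-P)$ by a map into such a subspace $V$, and average it over $S^1$. This reduces the claim to the classical fact that an equivariant self-map of the representation sphere $S^V$ has the same degree as its restriction to the fixed sphere~\cite{tomDieck}.
\end{proof}

\subsection{Twisted spinors}
Let $(\sigma,\alpha)$ be an admissible structure on a closed oriented Riemannian 4-manifold $X$, possibly disconnected. The spinor bundles of $\sigma$ are right $\mathbb H$-modules. Twist them by the $\Z/4$-bundle $\alpha$, with the generator acting by right multiplication by $j$, and call the resulting real bundles $S^\pm$. Conjugation by $j$ acts on $i\R$ by $-1$, so we may regard $\lambda$ as the twist of $i\R$. Thus $\lambda$-valued forms act on $S^\pm$, by Clifford multiplication and right multiplication. Locally this is the ordinary Seiberg--Witten setting.

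Let $q\colon S^+\to\Lambda^+\otimes\lambda$ be the usual quadratic map, scaled so that $\langle q(\phi)\cdot\phi,\phi\rangle=|\phi|^4$. Let $D$ be the Dirac operator. If $A\in\Omega^1(X;\lambda)$ and $D\phi+A\cdot\phi=0$, the Weitzenb\"ock formula gives
\begin{equation}\label{eq:weitz}
\tfrac12\Delta|\phi|^2\le-\tfrac14\scal|\phi|^2-\langle d^+A\cdot\phi,\phi\rangle,
\end{equation}
where $\Delta=d^*d$.

By the index theorem, the signature of each component of $X$ equals its $\lambda$-twisted signature, which is zero. So $D$ has index zero on each component. Admissibility also implies that $d^+$ is onto, with right inverse $R=(d^+)^*(d^+(d^+)^*)^{-1}$. Fix $p>4$ and set
\[\Phi\colon L^p_1(S^+)\to L^p(S^-),\qquad \Phi(\phi)=D\phi+R(q(\phi))\cdot\phi.\]
The nonlinear term factors through the compact inclusion $L^p_1\subset C^0$. The zeros of $\Phi$ are smooth by elliptic regularity. Applying \eqref{eq:weitz} at a maximum of $|\phi|$ shows that they satisfy
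\begin{equation}\label{eq:bound}
\sup|\phi|\le\kappa,\qquad\text{where }\ \kappa^2=\max\bigl(0,\sup(-\tfrac14\scal)\bigr).
\end{equation}
Hence they are bounded in $L^p_1$.

\begin{defn}
The \emph{twisted degree} $\dg(X,\sigma,\alpha)$ is the degree of $\Phi$.
\end{defn}

The bounds are uniform along a path of metrics, so $\dg$ is independent of the metric. It is multiplicative under disjoint union.

\begin{lem}\label{lem:one}
If $X$ has a metric of positive scalar curvature, or if $\lambda$ is trivial, then $\dg(X,\sigma,\alpha)=1$.
\end{lem}

\begin{proof}
In the first case $D$ is invertible, and the origin is the only zero by \eqref{eq:bound}. In the second case, right multiplication by $i$ is globally defined, and $\Phi$ commutes with the circle $\{e^{i\theta}\}$. We may choose $P$ complex linear. The fixed subspaces are zero, so Lemma~\ref{lem:circle} gives the result.
\end{proof}

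The second case is an instance of the fact that real Seiberg--Witten theory on two exchanged copies of a manifold is the ordinary theory on one copy; compare~\cite[\S4.2]{Li}.

\subsection{Mapping tori}
Let $L\subset S^3$ be a knot of determinant one. Let $\Sigma$ be its double branched cover, with covering involution $\tau$. A lift $\hat\tau$ of $\tau$ to the spinor bundle has square $-1$, so $I=\hat\tau j$ is a conjugate-linear involution. Give $S^1\times\Sigma$ the involution $\id\times\tau$ and the pulled-back real structure. The \emph{real monopole map} is
\begin{equation}\label{eq:real}
(A,\phi)\longmapsto\bigl(d^*A,\ d^+A-q(\phi),\ D\phi+A\cdot\phi\bigr),
\end{equation}
defined on $\tau$-anti-invariant imaginary forms and $I$-invariant spinors. Its finite-dimensional approximation is the real Bauer--Furuta invariant. We use the following result.

\begin{thm}[{\cite[Proposition~4.30]{Miyazawa}, \cite[Corollary~1.2]{Li}}]\label{thm:Li}
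The degree of \eqref{eq:real} is $|\Delta_L(i)|$, where $\Delta_L$ is the Alexander polynomial.
\end{thm}

\begin{prop}\label{prop:torus}
Let $Z_L$ be the mapping torus of $\tau$, with either orientation and either spin structure. If $\alpha$ generates $H^1(Z_L;\Z/4)$, then $\dg(Z_L,\sigma,\alpha)=|\Delta_L(i)|$.
\end{prop}

\begin{proof}
The structure is admissible because $\Sigma$ is a homology sphere. Reversing orientation replaces $L$ by its mirror, so it suffices to treat one orientation. Choose a $\tau$-invariant metric on $\Sigma$. Let $\Phi$ be the map associated to $(\R/2\Z)\times\Sigma$, with the product spin structure and no twisting. It commutes with $I$ and with translations in the circle coordinate $x$. Consider the subspaces
\[\mathcal E_0=\{\phi:\phi(x)=I\phi(x)\},\qquad \mathcal E_1=\{\phi:\phi(x+1)=I\phi(x)\}.\]
For the appropriate choice of the lift $\pm\hat\tau$, the restriction $\Phi|_{\mathcal E_1}$ is the map defining $\dg(Z_L,\sigma,\alpha)$.

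The $\tau$-anti-invariant cohomology of $S^1\times\Sigma$ vanishes, so $d^*\oplus d^+$ is invertible in \eqref{eq:real}. Deform the factor $A$ in the last entry of \eqref{eq:real} linearly to $R(q(\phi))$; this does not change the zeros. Then scale the term $q(\phi)$ in the middle entry to zero; the zeros stay bounded. By Theorem~\ref{thm:Li}, the map $\Phi|_{\mathcal E_0}$ therefore has degree $|\Delta_L(i)|$.

Translations preserve $\mathcal E_0$ and $\mathcal E_1$ and have the same fixed subspace in both. The kernel and cokernel of $D$ consist of translation-invariant spinors, so $P$ can be chosen equivariant. By Lemma~\ref{lem:circle}, the two restrictions have the same degree.
\end{proof}

\section{Circle sum formula}\label{sec:sum}

This section proves Theorem~\ref{thm:sum}. Write
\[U_1=X\setminus\nu(\gamma),\quad V_1=\nu(\gamma),\quad U_2=\nu(t),\quad V_2=Z\setminus\nu(t)\]
for the four compact \emph{pieces}. Their boundaries, with their twisted spin structures, are all identified with $N=S^1\times S^2$. We compare
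\begin{align*}
W&=(U_1\cup V_1)\sqcup(U_2\cup V_2)=X\sqcup Z,\\
W'&=(U_1\cup V_2)\sqcup(U_2\cup V_1)=(X\#_\gamma Z)\sqcup(S^1\times S^3).
\end{align*}

\subsection{Linear preliminaries}
In this subsection all forms and cohomology groups have coefficients in $\lambda$.

\begin{lem}
The twisted spin structure on $W'$ is admissible.
\end{lem}

\begin{proof}
This is clear for $S^1\times S^3$. The hypotheses and the exact sequence of $(Z,t)$ give $H^2(V_2,N)=0$. Hence $H^2(X\#_\gamma Z)$ injects into $H^2(U_1)$. Since $H^2(X)=0$, the map $H^2(U_1)\to H^3(V_1,N)$ is injective, and it factors through $H^2(N)$. So $H^2(X\#_\gamma Z)$ injects into $H^2(N)$. But this restriction factors through $H^2(V_2)$, which vanishes by duality.
\end{proof}

By Lemma~\ref{lem:one}, it remains to prove $\dg(W)=\dg(W')$. Fix a product metric on $N$ with $\scal=4$, and metrics on the pieces that are cylindrical on collars of their boundaries. For a piece $U$, let $U^+=U\cup([0,\infty)\times N)$.

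\begin{lem}\label{lem:inverse}
There is a linear map $R_U$ taking continuous self-dual forms $\omega$ supported in $U$ to 1-forms on $U^+$, such that
\[d^*R_U\omega=0,\qquad d^+R_U\omega=\omega,\qquad \sup_{U^+}|R_U\omega|\le c_U\sup_U|\omega|\]
for some constant $c_U$.
\end{lem}

\begin{proof}
On the end, $d^*\oplus d^+$ has the form $\partial_r+B$, with $B$ self-adjoint and elliptic. Choose $\delta>0$ smaller than the absolute value of every nonzero eigenvalue of $B$. Then $d^*\oplus d^+\colon e^{\delta r}L^p_1\to e^{\delta r}L^p$ is Fredholm~\cite{LockhartMcOwen}. Its cokernel is dual to the space of exponentially decaying pairs $(f,\xi)\in\Omega^0\oplus\Omega^+$ with $df+d^*\xi=0$. Integration by parts shows that $f=0$ and that $\xi$ is closed and coclosed.

By \cite[Proposition~4.9]{APS}, applied to the double cover, the space of $L^2$ harmonic 2-forms is isomorphic to the image of $H^2(U,N)\to H^2(U)$. This map factors through $H^2(W)=0$. So the operator is onto. Define $R_U\omega$ by applying a bounded right inverse to $(0,\omega)$.

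On the end, $R_U\omega$ is annihilated by $\partial_r+B$. By the choice of $\delta$, its eigenfunction expansion has no growing terms. Its $L^2$ norm on $\{r\}\times N$ is therefore nonincreasing in $r$. The uniform bound follows from interior elliptic estimates and $L^p_1\subset C^0$.
\end{proof}

\subsection{Decoupling the pieces}
Insert necks $[0,5n]\times N$ at the two gluing regions of $W$, and likewise for $W'$. We number the necks so that the $k$-th one starts at $U_k$. The constant $\kappa$ in \eqref{eq:bound} is the same for $W$ and $W'$ and does not depend on $n$.

Fix a smooth function $0\le\chi\le1$ on the pieces that equals $1$ outside the collars and vanishes near the boundaries. Extend it by zero over the necks. For each piece $U$, let $\beta_U$ be a cutoff that equals $1$ on $U$, vanishes beyond distance $n$ along the adjoining neck, and satisfies $|d\beta_U|\le2/n$. Define
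\[\Gamma(\phi)=\sum_U\beta_U\,R_U\bigl(\chi q(\phi)|_U\bigr).\]
Let $\|\phi\|_*$ be the supremum of $|\phi|$ over the four pieces. By Lemma~\ref{lem:inverse},
\[d^+\Gamma(\phi)=\chi q(\phi)+e(\phi),\]
where $e(\phi)$ is supported on the necks. Its pointwise norm as an endomorphism of $S^+$ is at most $c\,\|\phi\|_*^2/n$, with $c$ independent of $n$. Put
\[\Omega=\{\phi:\|\phi\|_*<\kappa+1\},\]
and fix $n\ge1$ so large that $|e(\phi)|\le\frac12$ on $\overline\Omega$.

\begin{lem}\label{lem:decouple}
The degree of $D\phi+\Gamma(\phi)\cdot\phi$ on $\Omega$ is $\dg(W)$. The same holds for $W'$.
\end{lem}

\begin{proof}
For $u\in[0,1]$, let $A_u=(1-u)R(q(\phi))+u\Gamma(\phi)$. Suppose $\phi\in\overline\Omega$ solves $D\phi+A_u\cdot\phi=0$. Then $\phi$ is smooth by elliptic regularity, and \eqref{eq:weitz} gives
\begin{equation}\label{eq:cases}
\tfrac12\Delta|\phi|^2\le
\begin{cases}
-\frac12|\phi|^2&\text{on the collars and necks},\\
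-\frac14\scal|\phi|^2-|\phi|^4&\text{elsewhere}.
\end{cases}
\end{equation}
A positive maximum of $|\phi|$ cannot occur in the first region, and in the second region it is at most $\kappa$. So the zeros in $\overline\Omega$ lie in $\Omega$ and are bounded in $L^p_1$, uniformly in $u$. For $u=0$, all zeros lie in $\Omega$ by \eqref{eq:bound}.
\end{proof}

\subsection{Exchanging the necks}
\begin{proof}[Proof of Theorem~\ref{thm:sum}]
Write the restriction of a spinor to the two necks as a pair $(\phi_1,\phi_2)$ on $[0,5n]\times N$. Let $\mathcal J(\phi_1,\phi_2)=(\phi_2,-\phi_1)$. Choose a smooth function $\theta(r)$ equal to $0$ for $r\le2n$ and to $\pi/2$ for $r\ge3n$. Define a map $\mathcal T$ from spinors on $W$ to spinors on $W'$ by
\[\mathcal T=1\ \text{ on }U_1,U_2,V_2,\qquad \mathcal T=-1\ \text{ on }V_1,\qquad \mathcal T=e^{\theta\mathcal J}\ \text{ on the necks}.\]
This gives isomorphisms of the Sobolev spaces of both $S^+$ and $S^-$, and it preserves $\|\cdot\|_*$.

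The form $\Gamma(\phi)$ is unchanged when $\phi$ is negated on a piece, and it vanishes for $n\le r\le4n$. Conjugation by $\mathcal T$ therefore carries the map of Lemma~\ref{lem:decouple} on $W'$ to the member $u=1$ of the family
\[\Psi_u(\phi)=D\phi+u\,d\theta\cdot\mathcal J\phi+\Gamma(\phi)\cdot\phi,\qquad u\in[0,1],\]
on $W$. The member $u=0$ is the map of Lemma~\ref{lem:decouple} on $W$.

Let $\phi\in\overline\Omega$ be a zero of $\Psi_u$, and suppose $\mu=\sup|\phi|>0$. On $[0,5n]\times N$, the pair $(\phi_1,\phi_2)$ solves the Dirac equation for the orthogonal connection $\nabla+u\mathcal J\,d\theta+\Gamma(\phi)$. The last two terms have disjoint supports, and $u\mathcal J\,d\theta$ contributes no curvature. So the Weitzenb\"ock formula shows that $w=|\phi_1|^2+|\phi_2|^2$ satisfies $\Delta w+w\le0$. The maximum principle gives
\[w\le2\mu^2\bigl(e^{-r}+e^{r-5n}\bigr).\]
For $2n\le r\le3n$ this is at most $4e^{-2n}\mu^2<\mu^2$. Hence $|\phi|$ attains its maximum away from the support of $d\theta$. There \eqref{eq:cases} holds, and we conclude that $\mu\le\kappa$.

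Thus $\Psi_0$ and $\Psi_1$ have the same degree on $\Omega$, and $\dg(W)=\dg(W')$.
\end{proof}

\section{A companion of degree three}\label{sec:companion}

We construct $Z$ by Dehn filling. This description makes both the fundamental group and the surgeries easy to compute.

\subsection{Construction}
The closure of the 3-braid $\sigma_1\sigma_2^{-1}$ is an unknot. In its double branched cover $S^3$, the braid axis lifts to the figure-eight knot. Let $F$ be the exterior of this lift, with meridian $\mu$ and longitude $\ell$. The covering involution $\tau$ preserves each fibre of the fibration $F\to S^1$. It acts on the torus $\partial F$ as translation by $\ell/2$.

Let $\Sigma$ be the homology sphere obtained by filling $F$ along $e=\mu+\ell$. The involution extends freely over the new solid torus. In the quotient, this filling is $\pm\frac12$-surgery on the axis. Choosing the sign of $\ell$ appropriately, we see that $(\Sigma,\tau)$ is the double branched cover of the closure $L$ of
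\[(\sigma_1\sigma_2)^6\,\sigma_1\sigma_2^{-1}.\]
Let $Z=Z_L$ be the mapping torus of $\tau$. It contains
\[Z^\circ=\bigl((\R/2\Z)\times F\bigr)\big/\bigl((x,y)\sim(x+1,\tau y)\bigr).\]
The boundary of $Z^\circ$ is a 3-torus. Its first homology has basis $\mu,\ell,t$, where $t$ is the linear loop with displacement $(1,\ell/2)$. The orbits of the circle action have class
\[z=2t-\ell.\]
For a primitive class $v$, let $Z^\circ(v)$ denote the filling by $T^2\times D^2$ in which $\partial D^2$ has class $v$. Then $Z=Z^\circ(e)$, and $t$ generates $H_1(Z)$.

\begin{proof}[Proof of Theorem~\ref{thm:companion}]
(i) In the reduced Burau representation with variable $u$, the braid $(\sigma_1\sigma_2)^6$ acts as the scalar $u^6$. The braid $\sigma_1\sigma_2^{-1}$ has determinant $1$ and trace $1-u-u^{-1}$. Hence, up to a unit,
\[(1+u+u^2)\,\Delta_L(u)=1+u^5-u^6+u^7+u^{12}.\]
This gives $|\Delta_L(-1)|=1$ and $|\Delta_L(i)|=3$. Now apply Proposition~\ref{prop:torus}.

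(ii) In $\pi_1(Z)=\pi_1(\Sigma)\rtimes\Z$, the element $z$ is central, $t^4=z^2\ell^2$, and $\mu=\ell^{-1}$. So $\mu^2$ becomes central when we impose $t^4=1$. Let $\Pi$ be the image of $\pi_1(\Sigma)$ in the quotient. Modulo its centre, $\Pi$ is a quotient of $\pi_1(F)/\langle\!\langle\mu^2\rangle\!\rangle$. The latter is dihedral of order ten, because the figure-eight knot is a two-bridge knot of determinant five. Thus $\Pi$ is solvable. It is also perfect, so it is trivial.

(iii) The classes $e,t,\ell$ form a basis. Push $t$ into the filling $T^2\times D^2$ and perform the surgery there. With the product framing, the filling becomes
\[\mathcal P=\bigl(S^1_t\times((S^1_\ell\times D^2)\setminus B^3)\bigr)\cup(D^2\times S^2).\]
This is the exterior of the unknotted torus in $S^4$, obtained by spinning an unknot in a ball. The classes $e$ and $t$ span the first homology of a parallel copy of the torus, and $\ell$ is its meridian. Rotating $D^2$ once along $S^1_t$ exchanges the two framings. So the other surgery also gives $\mathcal P$, with $t+e$ in place of $t$.

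By Montesinos~\cite{Montesinos}, every element of $SL_2(\Z)$ congruent to the identity modulo two, acting on the unknotted torus, extends to an orientation-preserving diffeomorphism of $S^4$. Such an extension preserves the Seifert framing of the torus. Consequently the linear map
\[e\mapsto e-2t,\qquad t\mapsto t,\qquad \ell\mapsto\ell\]
extends over $\mathcal P$ in both cases. Therefore each surgery on $t$ in $Z^\circ(e)$ is diffeomorphic to a surgery on $t$ in $Z^\circ(e-2t)=Z^\circ(\mu-z)$.

Let $f\colon F\to\R/2\Z$ be the $\tau$-invariant fibration, of degree one on $\mu$. The diffeomorphism $(x,y)\mapsto(x-f(y),y)$ of $Z^\circ$ takes $\mu$ to $\mu-z$ and fixes the class $t$. So we may replace $Z^\circ(\mu-z)$ by $Z^\circ(\mu)$. This is the mapping torus of a rotation of $S^3$, hence it is $S^1\times S^3$, and $t$ generates its fundamental group. Both surgeries on such a loop give $S^4$.
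\end{proof}

\begin{rem}
The knot $L$ is the $(-2,3,7)$-pretzel knot, whose degree was first computed in~\cite{Miyazawa}. The change of filling in (iii) follows a method of Pao~\cite{Pao}, which was applied to Miyazawa's examples by Hughes, Kim and Miller~\cite{HKM}.
\end{rem}

\subsection{Sums along loops of order four}
\begin{lem}\label{lem:sphere}
For any framed loop $\gamma\subset S^4$, the manifold $S^4\#_\gamma Z$ is diffeomorphic to $S^4$.
\end{lem}

\begin{proof}
The exterior of $\gamma$ is $D^2\times S^2$. So the sum is one of the two surgeries in Theorem~\ref{thm:companion}(iii).
\end{proof}

\begin{lem}\label{lem:top}
Let $X$ be a compact connected oriented 4-manifold with finite fundamental group, and let $\gamma$ be an interior framed loop of order four. Then $X\#_\gamma Z$ is homeomorphic to $X$ rel boundary.
\end{lem}

\begin{proof}
By Freedman's theorem, $\Sigma$ bounds a contractible topological 4-manifold, and $\tau$ extends to a homeomorphism of it~\cite{FQ}. The mapping torus of the extension is a topological 5-manifold $\mathcal V$ with boundary $Z$. The inclusion $\nu(t)\to\mathcal V$ is a homotopy equivalence, and it is simple because $\mathrm{Wh}(\Z)=0$.

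Attach $\mathcal V$ to $X\times[0,1]$ by identifying $\nu(t)$ with $\nu(\gamma)\times\{1\}$. This gives a cobordism rel boundary from $X$ to $X\#_\gamma Z$, and the inclusion of $X$ is a simple homotopy equivalence. By van Kampen's theorem,
\[\pi_1(X\#_\gamma Z)=\bigl(\pi_1(X)*\pi_1(Z)\bigr)/(\gamma=t).\]
Here $t^4=1$, so Theorem~\ref{thm:companion}(ii) shows that this group is $\pi_1(X)$. Thus the inclusion of the other end induces an isomorphism on $\pi_1$. By Poincar\'e duality it is also a homotopy equivalence. The topological $s$-cobordism theorem for finite fundamental groups~\cite[Theorem~7.1A]{FQ} finishes the proof.
\end{proof}

\section{Exotic knots and Seifert solids}\label{sec:knots}

For a 2-knot $J$, let $E(J)$ be its exterior and $M(J)=E(J)\cup(B^3\times S^1)$ the result of surgery on $J$. Every diffeomorphism of exteriors extends to the surgered manifolds~\cite{Gluck}. It takes the meridian $m$ to a conjugate of $m^{\pm1}$. The spin structure of $S^4$ induces a spin structure $\sigma_J$ on $M(J)$. The Gluck rotation exchanges the two spin structures of $S^2\times S^1$. So under the identification $M(J^*)=M(J)$, the structure $\sigma_{J^*}$ is the other spin structure.

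\subsection{The knots}\label{ssec:knots}
Let $K$ be the 3-twist-spun trefoil. Let $Q=S^3/Q_8$ be the three-fold branched cover of the trefoil, with covering transformation $h$. Let $Q^\circ$ be the complement of an invariant ball about a fixed point. By Zeeman~\cite{Zeeman},
\[E(K)=Q^\circ\times[0,1]\big/\bigl((y,1)\sim(h(y),0)\bigr),\]
and $M(K)$ is the mapping torus of $h$ on $Q$. The knot group is $Q_8\rtimes\langle m\rangle$. The element $m^3$ is central, and $m$ cyclically permutes the three subgroups of order four. By Gordon~\cite{Gordon}, the Gluck twist $K^*$ also lies in the standard $S^4$.

Fix an embedded loop $\gamma$ of order four in the interior of $Q^\circ$, and numbers $0=x_0<x_1<\dots<x_a<1$. In the interior of each slab $Q^\circ\times[x_{k-1},x_k]$, form the circle sum with $Z$ along a copy of $\gamma$. Performing these sums in $E(K)=E(K^*)$ turns $K$ into a knot $K_a$, and $K^*$ into its Gluck twist $K_a^*$. By repeated use of Lemma~\ref{lem:sphere}, both lie in the standard $S^4$. Define
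\[J_{a,b}=K_a\#K_b^*.\]

\begin{lem}\label{lem:J}
The knot $J_{a,b}$ is topologically isotopic to $J_{0,0}$, and its Gluck twist is $J_{b,a}$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:top} to each slab. This gives homeomorphisms $(S^4,K_a)\to(S^4,K)$ and $(S^4,K_b^*)\to(S^4,K^*)$ that are the natural identifications outside the interiors of the slabs. Their connected sum is an orientation-preserving homeomorphism of $S^4$ taking $J_{a,b}$ to $J_{0,0}$. It is a diffeomorphism on an open set, so it is isotopic to the identity by the disc theorem and the Alexander trick.

The exterior of a connected sum is the union of the two exteriors along $D^2_-\times S^1$ and $D^2_+\times S^1$. Here the hemispheres $D^2_\pm\subset S^2$ are identified by reflection in the equator. This reflection commutes with rotation about the poles. Applying the Gluck rotation to both boundary parametrizations therefore leaves the gluing unchanged, and it applies the Gluck rotation to the new boundary. Hence $J_{a,b}^*=K_a^*\#K_b=J_{b,a}$.
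\end{proof}

\subsection{Degrees of the covers}
Let $G=(Q_8\rtimes\langle m\rangle)/\langle m^3\rangle$, the binary tetrahedral group. Write $M=M(J_{a,b})$. It is the circle sum of $M(K_a)$ and $M(K_b)$ along their meridians, and
\[\pi_1(M)=(Q_8*Q_8)\rtimes\langle m\rangle.\]
Let $\rho_1,\rho_2\colon\pi_1(M)\to G$ be the quotient maps that kill $m^3$ and retain only the first or only the second copy of $Q_8$, respectively. Call an epimorphism $\rho\colon\pi_1(M)\to G$ \emph{special} if $\rho(m)^3=1$ and $\ker\rho$ contains a nontrivial element of finite order. This property is preserved by diffeomorphisms of exteriors.

\begin{lem}\label{lem:special}
Up to automorphisms of $G$, the special epimorphisms are $\rho_1$ and $\rho_2$.
\end{lem}

\begin{proof}
An epimorphism takes the commutator subgroup $Q_8*Q_8$ onto $[G,G]=Q_8$. Its kernel on each free factor is invariant under $m$, so it is trivial, the centre, or the whole factor. The centre is excluded because $Q_8$ does not contain $(\Z/2)^2$. Every element of finite order is conjugate into a factor. So a special epimorphism kills one factor and $m^3$, and hence factors through $\rho_1$ or $\rho_2$.
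\end{proof}

Choose a subgroup $H\cong\Z/4$ of $G$. For a special $\rho$, let $M_\rho$ be the six-fold cover of $M$ corresponding to $\rho^{-1}(H)$. Let $\alpha_\rho\in H^1(M_\rho;\Z/4)$ be the restriction of $\rho$.

\begin{prop}\label{prop:covers}
For either orientation and any spin structure $\sigma$, the structures $(\sigma,\alpha_{\rho_k})$ are admissible, and
\[\dg(M_{\rho_1},\sigma,\alpha_{\rho_1})=9^a,\qquad \dg(M_{\rho_2},\sigma,\alpha_{\rho_2})=9^b.\]
This holds for every choice of $H$ and of its generator.
\end{prop}

\begin{proof}
By symmetry it suffices to treat $\rho_1$. View $M$ as the result of $a+1$ circle sums on $M(K)$: there are $a$ with $Z$ and one with $M(K_b)$. On the fundamental group of each attached manifold, $\rho_1$ factors through the abelianization $\Z$. For $Z$ this follows from Theorem~\ref{thm:companion}(ii).

The cover of $M(K)$ in question is $S^1\times(S^3/H)$. It is admissible and has degree one by Lemma~\ref{lem:one}. We obtain $M_{\rho_1}$ from it by circle sums with cyclic covers of $Z$ and $M(K_b)$, one for each component of the preimage of each loop. Each of these cyclic covers retracts onto its distinguished loop, and $\lambda$ is pulled back by the retraction. So the surjectivity hypothesis of Theorem~\ref{thm:sum} holds.

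Each of the three subgroups of order four in $G$ is the stabilizer of two points of $G/H$, and the centre acts trivially. An element of order four therefore has two fixed points and two orbits of length two. Thus each copy of $\gamma$ contributes:
\begin{itemize}
\item two copies of $Z$ with $\alpha(t)$ odd, each of degree three;
\item two copies of the double cover $S^1\times\Sigma$, on which $\lambda$ is trivial.
\end{itemize}
The element $\rho_1(m)$ has two orbits of length three. So the meridian contributes two copies of the triple cover of $M(K_b)$. This cover is homeomorphic to $S^1\times Q$, and $\lambda$ is trivial on it.

The summands with trivial $\lambda$ have $b_2=0$, so they are admissible and have degree one by Lemma~\ref{lem:one}. Repeated use of Theorem~\ref{thm:sum} gives the value $3^{2a}$.
\end{proof}

\subsection{Spin bordism}
Proposition~\ref{prop:covers} does not see the spin structure, and so cannot by itself separate $J_{a,b}$ from its Gluck twist. The missing information is classical. It is a bordism form of the distinction between a spun 3-manifold and its Gluck twist; compare~\cite{Plotnick,Teichner}. Since $M$ has signature zero, a spin structure $\sigma$ and a homomorphism $\rho\colon\pi_1(M)\to G$ define a reduced class
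\[\varepsilon(\sigma,\rho)\in\widetilde\Omega^{\mathrm{spin}}_4(BG).\]

\begin{lem}\label{lem:bordism}
We have $\widetilde\Omega^{\mathrm{spin}}_4(BG)\cong\Z/2$. If $\sigma$ and $\sigma^*$ are the two spin structures on $M$, then $\varepsilon(\sigma,\rho_1)\ne\varepsilon(\sigma^*,\rho_1)$.
\end{lem}

\begin{proof}
The group $G$ acts freely on $S^3$. Its integral homology in degrees $1,\dots,5$ is $\Z/3,\,0,\,\Z/24,\,0,\,\Z/3$. In the reduced Atiyah--Hirzebruch spectral sequence, the only nonzero term of total degree four is
\[E^2_{3,1}=H_3(G;\Z/2)=\Z/2.\]
It survives, because $E^2_{5,0}=\Z/3$ and $E^2_{1,2}=0$. The spectral sequence is a module over $\Omega^{\mathrm{spin}}_*$. So if $Y$ is a closed spin 3-manifold over $BG$, its product with the nonbounding spin circle is nonzero exactly when $[Y]\ne0$ in $H_3(G;\Z/2)$.

Let $Y\cong Q\#Q\subset M$ be the hypersurface formed from the fibres at $x_0$ in the two summands. It is dual to a generator of $H^1(M;\Z)$. The class $(\rho_1)_*[Y]$ is the image of the generator $[Q]$ of $H_3(Q_8;\Z/2)$. It is nonzero because $Q_8$ is a Sylow 2-subgroup of $G$.

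Cut $(M,\sigma)$ and $S^1\times Y$ along a copy of $Y$ in each, and reglue crosswise. The result is $M$. It is spin bordant over $BG$ to the disjoint union, by attaching the product of $Y$ with a 2-dimensional 1-handle. The two spin structures on $S^1$ produce the two spin structures on $M$. Hence $\varepsilon(\sigma,\rho_1)-\varepsilon(\sigma^*,\rho_1)$ is the product of $Y$ with the nonbounding circle, which is nonzero.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:J} gives (i) and shows that $E(J_{a,b})\cong E(J_{b,a})$. Conversely, by Lemma~\ref{lem:special} and Proposition~\ref{prop:covers}, the exterior determines the set $\{9^a,9^b\}$. This proves (ii).

For (iii), it remains to show that $J=J_{a,b}$ is not equivalent to $J^*=J_{b,a}$ when $a\ne b$. An equivalence would induce a self-diffeomorphism $f$ of $M$ that preserves $E(J)$ and satisfies $f^*\sigma_{J^*}=\sigma_J$. The epimorphism $\rho_1\circ f_*$ is special. Its cover is carried by $f$ to $M_{\rho_1}$, so it has degree $9^a$, whether or not $f$ preserves orientation. Since $a\ne b$, Lemma~\ref{lem:special} and Proposition~\ref{prop:covers} show that $\rho_1\circ f_*$ equals $\rho_1$ up to an automorphism of $G$.

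Automorphisms of $G$ and reversal of orientation act trivially on $\widetilde\Omega^{\mathrm{spin}}_4(BG)\cong\Z/2$. Therefore
\[\varepsilon(\sigma_{J^*},\rho_1)=\varepsilon(\sigma_J,\rho_1\circ f_*)=\varepsilon(\sigma_J,\rho_1).\]
This contradicts Lemma~\ref{lem:bordism}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solids}]
Take the knot $K_a$ with $a=2n$. For $0\le k\le n$, let $Y_k$ be the fibre $Q^\circ\times\{x_k\}$, extended radially through the tubular neighbourhood of the knot. The homeomorphism $(S^4,K_a)\to(S^4,K)$ in the proof of Lemma~\ref{lem:J} takes each $Y_k$ to a page of the open book with binding $K$. The pages are ambient isotopic rel $K$. So the $Y_k$ are topologically ambient isotopic rel $K_a$.

Let $W_k$ be obtained by cutting $M(K_a)$ along $Q\times\{x_k\}$. Equivalently, $W_k$ is the exterior of $Y_k$ in $S^4$ with a 3-handle attached along a parallel copy of $\partial Y_k$. Its diffeomorphism type therefore depends only on the equivalence class of $Y_k$. By construction, $W_k$ is obtained from $Q\times[0,1]$ by circle sums with $Z$ along $a-k$ copies of $\gamma$ and $k$ copies of $h^{-1}(\gamma)$. These two loops generate different subgroups of $\pi_1(W_k)=Q_8$.

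For each subgroup $H\cong\Z/4$ of $Q_8$, take the corresponding two-fold cover of $W_k$, and let $X_{k,H}$ be its double. The folding map gives a class $\alpha\colon\pi_1(X_{k,H})\to H$. Give $X_{k,H}$ any orientation and spin structure. It is obtained from $S^1\times(S^3/H)$ by circle sums. A loop that generates $H$ contributes four copies of $\pm Z$ with $\alpha(t)$ odd. Any other loop contributes two copies of $\pm(S^1\times\Sigma)$ with $\lambda$ trivial.

As in Proposition~\ref{prop:covers}, the three values of $\dg(X_{k,H})$ are therefore
\[81^{\,a-k},\qquad 81^{\,k},\qquad 1.\]
This unordered triple is a diffeomorphism invariant of $W_k$, and it determines $k$ in the range $0\le k\le a/2$. Hence $Y_0,\dots,Y_n$ are pairwise inequivalent.
\end{proof}

\end{document}
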